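\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\re}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\na}{\nabla}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Efimov's Theorem for Proper Hypersurfaces]{Efimov's Theorem for Proper Hypersurfaces in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reilly and Yau asked whether a complete hypersurface of $\re^{n+1}$ can have Ricci curvature bounded above by a negative constant. We prove that a properly immersed hypersurface cannot, in any dimension. It is enough to assume that each divergent curve has unbounded image, and the Ricci bound may be replaced by a negative upper bound on the products of principal curvatures of opposite sign. We regard the support function as a potential on the locally projectively flat manifold defined by the Gauss map. Loftin showed that a definite potential on a compact such manifold forces the developing map to be injective with convex image. We reach this conclusion for potentials with proper gradient, assuming only a lower bound on the products of the eigenvalues of the Hessian.
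\end{abstract}

\maketitle

\section{Introduction}
An immersion $X:M^n\to\re^{n+1}$ is complete if every divergent curve in $M$ is sent to a curve of infinite length. Here a curve $[0,1)\to M$ is divergent if it eventually stays outside each compact set. We call a map $X$ \emph{weakly proper} if it is unbounded on every divergent curve. Proper maps are weakly proper, and weakly proper immersions are complete. Throughout, $M$ is connected and without boundary, $n\ge2$, and all data are smooth.

Efimov \cite{efimov64} proved that no complete surface in $\re^3$ has Gauss curvature bounded above by a negative constant (see also \cite{klotz72}). Reilly and Yau proposed that the same should hold for the Ricci curvature of a complete hypersurface in any dimension; see \cite{yau82,smyth-xavier}. Smyth and Xavier \cite{smyth-xavier} proved this for $n=3$. For $n\ge4$ they proved it when the sectional curvatures omit some real value. The case of entire graphs goes back to Chern \cite{chern65}. We make no further assumption on the curvature, and no assumption on the topology.

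\begin{thm}\label{ricci-thm}
Let $n\ge2$ and $c>0$. There is no weakly proper immersion $X:M^n\to\re^{n+1}$ with $\Ric\le-c$. In particular, there is no properly immersed hypersurface with $\Ric\le -c$.
\end{thm}

The Ricci bound enters only through the products of principal curvatures of opposite sign. Theorem \ref{ricci-thm} is a consequence of the following gap theorem.

\begin{thm}\label{gap-thm}
Let $X:M^n\to\re^{n+1}$ be a weakly proper immersion with principal curvatures $\kappa_1,\dots,\kappa_n$, and let $c>0$. If none of the products $\kappa_i\kappa_j$ takes a value in $(-c,0]$, then all of them are positive everywhere.
\end{thm}

For comparison, the principal curvature theorem of \cite{smyth-xavier} says that if both signs occur on a complete oriented hypersurface, then the positive and the negative principal curvatures each accumulate at zero. It leaves open the possibility that those of one sign are very large wherever one of the other sign is small. Theorem \ref{gap-thm} excludes this for weakly proper immersions.

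Our approach comes from Loftin's work \cite{loftin02} on locally projectively flat manifolds. He treats a section $u$ of the dual of the tautological bundle as a potential, and proves that on a compact manifold the conditions $u<0$, $u_{ij}>0$ make the developing map injective with convex image. His proof exhausts the universal cover by sublevel sets, and rules out a first level at which compactness fails by a maximum principle estimate for a Legendre transform. We follow this plan, with the Gauss map as the developing map and the support function as the potential. In our case $u_{ij}$ is indefinite, so a different estimate is needed. We add to the developing map a skew-symmetric matrix $J$ applied to the gradient of the potential, and use the maximum principle \emph{in the variable $J$}. The result is Theorem \ref{convex-thm} below: the Gauss map is injective with convex image.

\begin{rem}
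Convexity of the Gauss image is also the central step of Efimov's proof for surfaces, and for positively curved hypersurfaces it follows from the theorems of Hadamard and van Heijenoort \cite{heijenoort52}. Gradient maps of the plane with a bounded skew part added appear in Efimov \cite{efimov68}. The perturbation $\na u+\epsilon Jx$ has been used for the planar Monge-Amp\`ere equation by \v Sver\'ak and by Kirchheim; see \cite{kirchheim03}. The test domains in Section \ref{criterion} are modeled on Hartogs' continuity principle.
\end{rem}

\begin{rem}
We do not settle the question of Reilly and Yau for all complete immersions. Theorem \ref{ricci-thm} shows that a counterexample would have to contain a divergent curve which stays in a bounded region of $\re^{n+1}$.
\end{rem}

\section{The support function as a potential}\label{potential}
Let $\nu:M^n\to\sph^n$ be a local diffeomorphism, and give $M$ the pulled back metric. For a function $u$ on $M$, put
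$$X=\na u+u\nu:M\to\re^{n+1},\qquad A=\na^2u+u\,\mathrm{Id}.$$
Here we identify $T_pM$ with $\nu(p)^\perp$ by $d\nu$. Then $u=\ip X\nu$ and $dX=A$. We write $a_1,\dots,a_n$ for the eigenvalues of $A$.

An oriented hypersurface $X$ with nonzero principal curvatures is always of this form. Its Gauss map $\nu$ is a local diffeomorphism, $u=\ip X\nu$ is its support function, and $a_i=1/\kappa_i$.

The map $\nu$ is a developing map for a projectively flat structure on $M$. The positive half of the tautological bundle $\tau$ is $M\times\re^+$, and it develops into $\re^{n+1}$ by
$$Y(p,r)=r\nu(p).$$
The function $\hat u(p,r)=ru(p)$ is linear on the fibers, so it is a section of $\tau^*$. In the local coordinates $Y$, the gradient of $\hat u$ is $X$. Its Hessian $P=\partial X/\partial Y$ has eigenvalues $a_1/r,\dots,a_n/r$ and $0$. On the affine chart $Y=(t^1,\dots,t^n,1)$, this Hessian restricts to the tensor $u_{ij}$ of Loewner-Nirenberg \cite{loewner-nirenberg} and Loftin \cite{loftin02}, and $X=(\hat u_1,\dots,\hat u_n,-v)$, where $v$ is the Legendre transform.

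For skew-symmetric matrices we use the inner product $\ip JS=\frac12\operatorname{tr}(J^\top S)$. The norm $|J|$ is then at least the operator norm. Define $a\wedge b$ by $(a\wedge b)x=\ip bx a-\ip ax b$. If $a\perp b$, then $|a\wedge b|=|a||b|$.

The curvature hypothesis is used only through the next lemma.

\begin{lem}\label{skew-lem}
Let $k>0$, and suppose $a_ia_j\ge-k^2$ at $p$ for all $i,j$. If $J$ is skew-symmetric and $k|J|<r$, then the differential of $Y+JX$ is invertible at $(p,r)$.
\end{lem}

\begin{proof}
Suppose $x+JPx=0$. Then $\ip x{Px}=-\ip{JPx}{Px}=0$. Let $\alpha\ge0$ and $-\beta\le0$ be the largest and smallest eigenvalues of $P$, so that $\alpha\beta\le k^2/r^2$. The matrix $(\alpha-P)(P+\beta)$ is positive semidefinite, and so
$$|Px|^2\le\alpha\beta|x|^2+(\alpha-\beta)\ip x{Px}\le\frac{k^2}{r^2}|x|^2.$$
Thus $|x|\le|J||Px|\le(k|J|/r)|x|$, which gives $x=0$.
\end{proof}

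\section{A criterion for convexity}\label{criterion}
This section contains the main estimate. We use two standard facts about lifting paths, from a given initial point, through a local diffeomorphism. First, in a continuous family of paths, those which lift form an open subfamily, and on it the endpoint of the lift is continuous. Second, if a path on $[0,1]$ has a lift on $[0,1)$ which is not divergent, then the lift extends to $[0,1]$.

\begin{prop}\label{convex-prop}
Let $N$ be a connected manifold of dimension $m\ge2$, let $W\subset\re^m$ be open and convex, and let $Y:N\to W$ and $X:N\to\re^m$ be smooth. Assume the following.
\begin{enumerate}
\item There is a $\kappa>0$ such that, for each skew-symmetric $J$, the differential of $Y+JX$ is invertible wherever $|J|(1+|X|)<\kappa$.
\item There is no divergent curve in $N$ along which $X$ is bounded and $Y$ stays in a compact subset of $W$.
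\end{enumerate}
Then $Y$ is a diffeomorphism onto a convex domain.
\end{prop}

By assumption 1, $Y$ is a local diffeomorphism. Say that $q\in N$ \emph{has radius} $\rho$ if $Y$ has a continuous section, passing through $q$, over the open ball of radius $\rho$ centered at $Y(q)$. The proposition follows from the fact that a segment can be thickened by an amount which depends only on the radii of its ends.

\begin{lem}\label{tube-lem}
Under the assumptions of Proposition \ref{convex-prop}, let $p\ne p'$ have radius $2\rho$. Suppose the segment from $Y(p)$ to $Y(p')$ lifts to a path from $p$ to $p'$. Then this lift extends to a continuous section of $Y$ over the open $\rho$-neighborhood of the segment.
\end{lem}

\begin{proof}
Choose Euclidean coordinates $z=(\sigma,\xi)\in\re\times\re^{m-1}$ in which $Y(p)=(-\ell,0)$ and $Y(p')=(\ell,0)$. Since $W$ is convex, it contains the open $2\rho$-neighborhood of the segment.

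On the open set of pairs $(J,q)$ with $|J|(1+|X(q)|)<\kappa$, the map
$$F(J,q)=\bigl(J,\,Y(q)+JX(q)\bigr)$$
is a local diffeomorphism. To a point $(J,\sigma,\xi)$ associate the polygonal path with successive vertices
$$(0,-\ell,0),\quad(J,-\ell,0),\quad(J,\sigma,0),\quad(J,\sigma,\xi).$$
Let $\mathcal O$ be the set of points $(J,z)$ whose path lifts through $F$ starting at $(0,p)$, and let $(J,\psi(J,z))$ be the endpoint of the lift. Then $\mathcal O$ is open, $\psi:\mathcal O\to N$ is continuous, and
\begin{equation}\label{section-eq}
Y(\psi)+JX(\psi)=z.
\end{equation}

We first choose the sublevel sets. For $\epsilon>0$ and $0<h\le\rho^2$, put
$$\phi(z)=|\xi|^2-\epsilon\sigma^2,\qquad T_h=\{z:\ |\sigma|\le\ell,\ \phi(z)\le h\}.$$
Fix $\epsilon$ so small that $\epsilon\ell^2\le\rho^2$, and that $\{0\}\times T_h\subset\mathcal O$ for some $h>0$. This is possible because the segment lifts. Note that $|\xi|\le\sqrt2\rho$ on each $T_h$. Let $h_*$ be the supremum of those $h\le\rho^2$ with $\{0\}\times T_h\subset\mathcal O$. If $h_*=\rho^2$, then $\psi(0,\cdot)$ is a section over $\{|\sigma|\le\ell,\ |\xi|<\rho\}$. Together with the given sections over the two end balls, this proves the lemma. So we assume $h_*<\rho^2$ and seek a contradiction.

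Consider the compact set $Q=\{|\sigma|\le\ell,\ h_*/2\le\phi\le\rho^2\}$. There is a $\theta>0$ such that, for each $z\in Q$ and each unit vector $w$, some unit vector $a\perp w$ satisfies
\begin{equation}\label{theta-eq}
|\ip{\na\phi(z)}a|>\theta\qquad\mbox{or}\qquad\phi(a)<-\theta.
\end{equation}
By compactness it is enough to check this with $\theta=0$. If $w$ is not parallel to $\na\phi(z)=2(-\epsilon\sigma,\xi)$, the first inequality can be met. If it is parallel, we normalize the vector $(|\xi|^2,\epsilon\sigma\xi)$. This vector is orthogonal to $\na\phi(z)$, and the value of $\phi$ on it is $-\epsilon|\xi|^2\phi(z)<0$.

Next we fix the constants. Let $\eta=\frac12\min(\rho,\kappa)$. Choose levels
$$h_*/2\le h_0<h_*<h_1\le\rho^2$$
so close together that $b=h_1-h_0$ satisfies
\begin{equation}\label{gap-eq}
\frac{2b}\eta<\theta,\qquad\frac b{\eta^2}<\theta.
\end{equation}
Let $E$ be the union of $T_{h_0}$ and the two end disks $T_{h_1}\cap\{|\sigma|=\ell\}$. The set $\{0\}\times E$ is compact and lies in $\mathcal O$. Hence for all small $\delta>0$, the set
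$$\mathcal E=\{|J|\le\delta\}\times E$$
lies in $\mathcal O$, and $|X\circ\psi|$ is bounded on it independently of $\delta$. Put
$$R=\frac\eta\delta,\qquad\Lambda=\frac b{\delta^2},$$
and fix $\delta<\kappa/2$ so small that $|X\circ\psi|<R$ on $\mathcal E$.

For $h_0\le h\le h_1$, define the compact sets
$$\mathcal T_h=\bigl\{(J,z):\ |\sigma|\le\ell,\ \max(\phi(z),h_0)+\Lambda|J|^2\le h\bigr\}.$$
On each of them $|J|\le\delta$ and $z\in T_{h_1}$. Call $h$ \emph{good} if $\mathcal T_h\subset\mathcal O$ and $|X\circ\psi|<R$ on $\mathcal T_h$. The level $h_0$ is good, since $\mathcal T_{h_0}\subset\mathcal E$. The level $h_1$ is not, since $\mathcal T_{h_1}$ contains $\{0\}\times T_{h_1}$. By compactness, the good levels form a relatively open subinterval of $[h_0,h_1]$. So there is a first level $h>h_0$ which is not good.

We claim that $\mathcal T_h\subset\mathcal O$, and that $|X\circ\psi|\le R$ there. Let $(J,\sigma,\xi)\in\mathcal T_h\setminus\mathcal E$. Then $\phi(\sigma,\xi)>h_0$, and in particular $\xi\ne0$. For $0\le s<1$, the point $(J,\sigma,s\xi)$ therefore lies in $\mathcal T_{h'}$ for some $h'<h$. Along the curve $s\mapsto\psi(J,\sigma,s\xi)$ we thus have $|X|<R$. By (\ref{section-eq}), $Y$ stays within distance $\delta R\le\rho/2$ of $T_{h_1}$, and so in a compact subset of $W$. By assumption 2 the curve is not divergent in $N$. As $\delta(1+R)<\kappa$, the corresponding lift is not divergent in the domain of $F$ either. It therefore extends to $s=1$, which proves the claim.

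Since $h$ is not good, there is a point $(J,z)\in\mathcal T_h$ such that $q=\psi(J,z)$ has $|X(q)|=R$. This point lies neither in $\mathcal E$ nor in any earlier $\mathcal T_{h'}$. Thus
$$|\sigma|<\ell,\qquad\phi(z)>h_0,\qquad\phi(z)+\Lambda|J|^2=h,$$
and in particular $z\in Q$.

Now hold $q$ fixed and vary $J$. Let $w=X(q)/R$, let $a$ be any unit vector orthogonal to $w$, and put $S=a\wedge w$. Then $|S|=1$ and $SX(q)=Ra$, so
$$F(J+sS,q)=(J+sS,\,z+sRa).$$
Near $(J,z)$ the section given by $\psi$ is the local inverse of $F$. Hence $\psi(J+sS,z+sRa)=q$ for small $|s|$. Because $|X(q)|=R$, none of these points lies in an earlier $\mathcal T_{h'}$. It follows that
$$g(s)=\phi(z+sRa)+\Lambda|J+sS|^2$$
has a local minimum at $s=0$. The conditions $g'(0)=0$ and $g''(0)\ge0$ give
$$|\ip{\na\phi(z)}a|\le\frac{2\Lambda\delta}R=\frac{2b}\eta,\qquad-\phi(a)\le\frac\Lambda{R^2}=\frac b{\eta^2}.$$
These hold for every unit vector $a\perp w$. In view of (\ref{gap-eq}), this contradicts (\ref{theta-eq}).
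\end{proof}

\begin{proof}[Proof of Proposition \ref{convex-prop}]
Fix $p\in N$. Let $U$ be the set of endpoints of lifts, starting at $p$, of straight segments. This set is open and contains $p$. Let $q$ be in its closure, and choose $\rho$ so that $p$ and $q$ have radius $3\rho$. The section through $q$ over the $\rho$-ball contains a point $p'\in U\setminus\{p\}$, and $p'$ has radius $2\rho$. Lemma \ref{tube-lem} gives a section over a convex set which passes through both $p$ and $q$. So $q\in U$, and therefore $U=N$. Thus any two points of $N$ are joined by the lift of a segment. This shows that $Y$ is injective and that its image is convex.
\end{proof}

\section{Convexity of the Gauss image}\label{gauss}
We return to the notation of Section \ref{potential}. For a domain $\Omega\subset\sph^n$, let $\mathcal C=\re^+\Omega$ be the open cone over it.

\begin{thm}\label{convex-thm}
Let $\nu:M^n\to\sph^n$ be a local diffeomorphism, and let $u$ be a function on $M$. Suppose that $X=\na u+u\nu$ is weakly proper, and that for some $C>0$
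$$a_ia_j\ge-C^2(1+|X|)^2\quad\mbox{for all }i,j.$$
Then $\nu$ is a diffeomorphism onto a domain $\Omega$. Either $\Omega=\sph^n$, or the cone $\mathcal C$ is convex and lies in an open half-space $\{\ip Ze>0\}$.
\end{thm}

\begin{proof}
Let $e$ be a unit vector, and let $V$ be a component of $\{\ip\nu e>0\}\subset M$. Put
$$W=\{Z\in\re^{n+1}:\ip Ze>1\},\qquad N=\{(p,r):p\in V,\ r\nu(p)\in W\}.$$
Then $N$ is a component of $Y^{-1}(W)$, and $r>1$ on $N$. By Lemma \ref{skew-lem}, assumption 1 of Proposition \ref{convex-prop} holds with $\kappa=1/C$. For assumption 2, take a curve in $N$ along which $X$ is bounded and $Y$ stays in a compact subset of $W$. Its projection to $M$ is not divergent, and $r=|Y|$ stays in a compact interval. So at its open end the curve accumulates at a point of $Y^{-1}(W)$, and this point lies in $N$. The proposition now shows that $\nu$ maps $V$ diffeomorphically onto a convex subset of the hemisphere centered at $e$.

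Fix $p\in M$, and let $M'=M\setminus\nu^{-1}(-\nu(p))$. We have removed a closed discrete set, so $M'$ is connected. Let $U\subset M'$ be the open set of points joined to $p$ by a geodesic of length less than $\pi$. Suppose $q_k\in U$ converge to $q\in M'$. Choose an open hemisphere containing $\nu(p)$ and $\nu(q)$, and let $V$ be the component of its preimage which contains $p$. For large $k$ the geodesic from $p$ to $q_k$ lies in $V$. So $q\in V$, and $q\in U$ by the previous paragraph. Hence $U=M'$.

Since $p$ is arbitrary, $\nu$ is injective, and $\Omega$ contains the shorter arc between any two of its points which are not antipodal. Suppose $\Omega$ contains a pair $\pm z$. Joining $z$ to the points near $-z$, we see that $\Omega=\sph^n$. Otherwise $\mathcal C$ is an open convex cone which omits the origin, and so it lies in an open half-space bounded by a hyperplane through the origin.
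\end{proof}

\begin{rem}
The exponent $2$ in Theorem \ref{convex-thm} cannot be increased. For $\beta>1$, the surface of revolution with radius $(1+x_3^2)^{\beta/2}$ is proper and negatively curved, and $-a_1a_2$ grows like $|X|^{4-2/\beta}$. Its Gauss image is the sphere with both poles removed.
\end{rem}

When the lower bound is constant, Proposition \ref{convex-prop} also applies to the perturbed maps $Y+J_0X$. Their injectivity gives an estimate for pairs of points. We regard $X$ as a function on $\mathcal C$ which is homogeneous of degree zero.

\begin{prop}\label{two-point}
Suppose that $X$ is weakly proper, that $a_ia_j\ge-1$ for all $i,j$, and that $\Omega\ne\sph^n$. Let $Z,Z'\in\mathcal C$ be linearly independent, and let $d$ be the distance from the origin to the line through them. If
$$\ip{X(Z)-X(Z')}{Z-Z'}=0,$$
then the component $\zeta$ of $X(Z)-X(Z')$ orthogonal to the span of $Z$ and $Z'$ satisfies $|\zeta|\le2|Z-Z'|/d$.
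\end{prop}

\begin{proof}
Multiply $Z$ and $Z'$ by a common positive factor to make $d=2$. Let $2e$ be the point of the line closest to the origin. Then $Z$ and $Z'$ lie in the convex set $N=\mathcal C\cap W$, where $W=\{\ip\cdot e>1\}$. The vectors $e$ and $Z-Z'$ form an orthogonal basis of the span of $Z$ and $Z'$. So $X(Z)-X(Z')-\zeta$ is a multiple of $e$.

Suppose $|\zeta|>|Z-Z'|$, and put
$$J_0=-\frac{(Z-Z')\wedge\zeta}{|\zeta|^2},\qquad Y_0=Y+J_0X.$$
Then $|J_0|<1$, $J_0e=0$ and $J_0\zeta=-(Z-Z')$. Hence $Y_0(Z)=Y_0(Z')$.

On the other hand $\ip{Y_0}e=\ip Ye$, so $Y_0$ maps $N$ into $W$. By Lemma \ref{skew-lem}, the pair $Y_0,X$ satisfies assumption 1 of Proposition \ref{convex-prop} with $\kappa=1-|J_0|$. If $X$ is bounded along a curve and $Y_0$ stays in a compact subset of $W$, then $Y$ also stays in a compact subset of $W$. So assumption 2 holds as in the proof of Theorem \ref{convex-thm}. Therefore $Y_0$ is injective on $N$, a contradiction.
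\end{proof}

This estimate limits the directions in which $X$ can go to infinity.

\begin{lem}\label{direction-lem}
Under the assumptions of Proposition \ref{two-point}, let $\nu_k\in\Omega$ be a sequence with
$$\nu_k\to\nu_*,\qquad|X(\nu_k)|\to\infty,\qquad\frac{X(\nu_k)}{|X(\nu_k)|}\to w.$$
Then either $w=\pm\nu_*$, or else $\ip w{\nu_*}=0$ and $\ip wZ\ne0$ for all $Z\in\mathcal C$.
\end{lem}

\begin{proof}
Assume $w\ne\pm\nu_*$. We show first that the hyperplane $\Pi=\{Z:\ip wZ=\ip w{\nu_*}\}$ misses $\mathcal C$. The span of $w$ and $\nu_*$ meets $\Pi$ in a line, and $\dim\Pi\ge2$. So if $\Pi$ meets $\mathcal C$, there is a $Z\in\Pi\cap\mathcal C$ with $w,\nu_*,Z$ linearly independent. For $s$ in a small interval about zero,
$$\frac{\ip{X(\nu_k)-X(Z+sw)}{\nu_k-Z-sw}}{|X(\nu_k)|}\longrightarrow\ip w{\nu_*-Z-sw}=-s$$
uniformly. Thus for large $k$ the left side vanishes at some $s_k$, with $s_k\to0$. Apply Proposition \ref{two-point} to $\nu_k$ and $Z+s_kw$. These converge to a linearly independent pair, and $X(Z+s_kw)$ is bounded. So the component of $X(\nu_k)$ orthogonal to their span is bounded. Dividing by $|X(\nu_k)|$, we find that $w$ lies in the span of $\nu_*$ and $Z$, contrary to the choice of $Z$.

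Hence the affine function $\ip w{Z-\nu_*}$ has a constant nonzero sign on $\mathcal C$. It takes opposite values at the points $0$ and $2\nu_*$ of the closure of $\mathcal C$. Both values must vanish, so $\ip w{\nu_*}=0$, and the lemma follows.
\end{proof}

\section{The main theorem}
We first prove Theorem \ref{gap-thm}. Weak properness is preserved by passing to a double cover, so we may assume that there is a unit normal $\nu$. After a dilation, $c=1$. The principal curvatures do not vanish, so we are in the setting of Section \ref{potential}, with $A$ invertible and $a_ia_j\ge-1$. The signature of $A$ is constant. It is therefore enough to find one point at which $A$ is semidefinite.

A local extremum of a height function $\ip Xz$, $z\ne0$, is such a point. This settles the case of compact $M$. Otherwise, by Theorem \ref{convex-thm}, we may identify $M$ with a convex domain $\Omega$ in a hemisphere $\{\ip\nu e>0\}$, where $|e|=1$. In particular $M$ is homeomorphic to $\re^n$.

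\begin{lem}\label{compact-lem}
Let $p\in M$ and $R>|X(p)|$. There is a compact set $K\subset M$ containing $p$, with nonempty connected boundary, such that $|X|=R$ on $\partial K$.
\end{lem}

\begin{proof}
Let $D$ be the component of $\{|X|<R\}$ which contains $p$. Cover $\overline D$ by a locally finite family of connected, relatively compact open sets, each meeting $\overline D$ and contained in $\{|X|<R+1\}$. The graph which records their intersections is connected and locally finite. If it were infinite, it would contain an infinite simple path, and this would give a divergent curve on which $X$ is bounded. So $\overline D$ is compact.

Identify $M$ with $\re^n$, let $V$ be the unbounded component of $M\setminus\overline D$, and put $K=M\setminus V$. Then $K$ is compact and $\partial K\subset\partial D$. The closed connected sets $K$ and $\overline V$ cover $\re^n$. Since $\re^n$ is unicoherent, their intersection $\partial K$ is connected.
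\end{proof}

Fix $p\in M$, put $z=\nu(p)$, and choose $\gamma>0$ so that $\mathcal C$ contains the ball of radius $2\gamma$ about $z$. In the second case of Lemma \ref{direction-lem} we have $|\ip wz|\ge2\gamma$. Recall that $u=\ip X\nu$. By Lemma \ref{direction-lem} and the compactness of $\sph^n\times\sph^n$, every point with $|X|$ sufficiently large satisfies
\begin{equation}\label{case-one}
|u|>\tfrac23|X|
\end{equation}
or
\begin{equation}\label{case-two}
|u|<\tfrac13|X|\quad\mbox{and}\quad|\ip Xz|>\gamma|X|.
\end{equation}
These conditions are open and mutually exclusive. Take $R$ large, and let $K$ be as in Lemma \ref{compact-lem}. Since $\partial K$ is connected, one of the two conditions holds on all of it.

Suppose (\ref{case-two}) holds on $\partial K$. Then for one choice of sign, $\pm\ip Xz>\gamma R$ on $\partial K$. For large $R$ this exceeds the value at $p$. So $\pm\ip Xz$ has an interior minimum on $K$, and we are done.

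Suppose (\ref{case-one}) holds on $\partial K$. Since $0<\ip\nu e\le1$, for one choice of sign we have $\pm u/\ip\nu e>\frac23R$ on $\partial K$. For large $R$ this quotient attains its minimum $\mu$ over $K$ at an interior point $q$. The function $f=\pm u-\mu\ip\nu e$ is then nonnegative near $q$ and vanishes at $q$. The operator $f\mapsto\na^2f+f\,\mathrm{Id}$ annihilates $\ip\nu e$. So at $q$,
$$\pm A=\na^2f+f\,\mathrm{Id}=\na^2f\ge0.$$
This proves Theorem \ref{gap-thm}.

\begin{proof}[Proof of Theorem \ref{ricci-thm}]
Suppose $X$ is such an immersion, and let $H=\sum\kappa_i$. By the Gauss equation, the eigenvalues of the Ricci tensor are
$$\kappa_i(H-\kappa_i)\le-c.$$
So no principal curvature vanishes, and both signs occur at every point. Let $\lambda>0$ and $-\mu<0$ be principal curvatures at the same point. Then
$$\lambda-H\ge\frac c\lambda,\qquad\mu+H\ge\frac c\mu.$$
Adding these gives $\lambda+\mu\ge c(\lambda+\mu)/(\lambda\mu)$, and so $\lambda\mu\ge c$. Thus no product $\kappa_i\kappa_j$ lies in $(-c,0]$, although some of the products are negative. This contradicts Theorem \ref{gap-thm}.
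\end{proof}

\begin{thebibliography}{10}

\bibitem{chern65}
S.-S. Chern.
\newblock On the curvatures of a piece of hypersurface in {E}uclidean space.
\newblock {\em Abh. Math. Sem. Univ. Hamburg}, 29:77--91, 1965.

\bibitem{efimov64}
N.~V. Efimov.
\newblock Generation of singularities on surfaces of negative curvature.
\newblock {\em Mat. Sb.}, 64(106):286--320, 1964.

\bibitem{efimov68}
N.~V. Efimov.
\newblock Differential criteria for homeomorphism of certain mappings with application to the theory of surfaces.
\newblock {\em Mat. Sb.}, 76(118):499--512, 1968.

\bibitem{kirchheim03}
B.~Kirchheim.
\newblock {\em Rigidity and Geometry of Microstructures}.
\newblock Lecture notes, Max Planck Institute for Mathematics in the Sciences, Leipzig, 2003.

\bibitem{klotz72}
T.~Klotz~Milnor.
\newblock Efimov's theorem about complete immersed surfaces of negative curvature.
\newblock {\em Advances in Math.}, 8:474--543, 1972.

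\bibitem{loewner-nirenberg}
C.~Loewner and L.~Nirenberg.
\newblock Partial differential equations invariant under conformal or projective transformations.
\newblock In {\em Contributions to Analysis}, pages 245--272. Academic Press, 1974.

\bibitem{loftin02}
J.~C. Loftin.
\newblock Riemannian metrics on locally projectively flat manifolds.
\newblock {\em Amer. J. Math.}, 124:595--609, 2002.

\bibitem{smyth-xavier}
B.~Smyth and F.~Xavier.
\newblock Efimov's theorem in dimension greater than two.
\newblock {\em Invent. Math.}, 90:443--450, 1987.

\bibitem{heijenoort52}
J.~van Heijenoort.
\newblock On locally convex manifolds.
\newblock {\em Comm. Pure Appl. Math.}, 5:223--242, 1952.

\bibitem{yau82}
S.-T. Yau.
\newblock Problem section.
\newblock In {\em Seminar on Differential Geometry}, volume 102 of {\em Ann. of Math. Stud.}, pages 669--706. Princeton University Press, 1982.

\end{thebibliography}

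\end{document}
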